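\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\ii{^{-1}}
\def\diff{{\rm Diff}}

\begin{document}

\title[Finitely presented groups of critical regularity]{Finitely presented groups of critical regularity: periodic trees and metric properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every rational number $\alpha>1$ we construct a finitely presented group, in fact one of type $F_\infty$, which acts faithfully on the interval and on the circle by $C^\beta$ diffeomorphisms for all $\beta<\alpha$, but not by $C^\alpha$ diffeomorphisms. Hence any two regularities $1\le r<s\le\infty$ are distinguished by a finitely presented group. The groups are split extensions of abelian groups by Thompson's group $F$, and their elements are described by binary trees whose labels are eventually periodic up to multiplication by an algebraic integer.
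\end{abstract}

\maketitle

\section*{Introduction}

How smoothly a group can act on a compact one-manifold is measured by its critical regularity, the supremum of those $r$ for which it has a faithful action of class $C^r$. Navas \cite{navasicm} asked whether finitely generated groups can tell any two regularities apart. Kim and Koberda \cite{kk} showed that they can, by realizing every real number $\alpha\ge1$ as the critical regularity of a finitely generated group, and Mann and Wolff \cite{mw} later gave another construction. These constructions do not provide finite presentations, and they leave the problem of whether finitely presented groups can do the same. There are finitely presented examples in low regularity, such as nilpotent groups \cite{cjn,jnr} and certain free products \cite{kkr}; see \cite{kkbook} for an account. To our knowledge, no finitely presented group was known to have critical regularity strictly between $2$ and $\infty$, or to distinguish $C^k$ from $C^{k+1}$ for some $k\ge2$.

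Here we solve this problem. We show that every rational number $\alpha>1$ is the critical regularity of an explicit group $G_\alpha$ of type $F_\infty$, both on the interval and on the circle. The construction resembles one in the study of the automorphism group of Thompson's group $F$ by Burillo and Cleary \cite{bc}. They describe an automorphism by a finite tree diagram together with a pattern repeated in infinitely many boxes. The repetition keeps the group finitely presented, while a single generator acts in all the boxes at once, and counting these boxes gives their metric estimates. We repeat a pattern along all the branches of the binary tree, multiplying it at each step by a small algebraic integer. The group is still finitely presented. For a generator to be smooth, each box must now be long compared with the pattern it carries, and the boxes have to fit in an interval. This determines the critical regularity.

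The groups $G_\alpha$ are close relatives of the generalized Thompson groups of Tanushevski \cite{tan} and of Witzel and Zaremsky \cite{wz}, and we obtain their finiteness properties by the usual method for such groups. Comparing displacements with lengths of intervals is a classical source of obstructions to smoothness, central to \cite{tsuboi} and \cite{kk}. We also use the random control of distortion of Deroin, Kleptsyn and Navas \cite{dkn}, and a rigidity theorem for $F$ due to Brum, Matte Bon, Rivas and Triestino \cite{bmrt}.

\section{Background on $F$ and on regularity}

Thompson's group $F$ consists of the orientation-preserving piecewise-linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes powers of $2$. For a finite binary word $w$, let $I_w$ be the closed interval of numbers with a binary expansion beginning with $w$, and let $d_w$ be its midpoint. Each point of the set $D$ of dyadic numbers in $(0,1)$ equals $d_w$ for exactly one $w$. An element of $F$ is given by two finite binary trees with the same number of leaves, and maps the intervals of the leaves of the first linearly onto those of the second.

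We use the following facts, for which we refer to Cannon, Floyd and Parry \cite{cfp}. The commutator subgroup $F'$ is simple and consists of the elements which are the identity near $0$ and $1$. Every proper quotient of $F$ is abelian, and $F$ has no nonabelian free subgroups. For dyadic $x<y$, the subgroup $F_{[x,y]}$ of elements supported in $[x,y]$ is isomorphic to $F$. Finally, $F$ is transitive on increasing tuples of points of $D$ of any given length, and if $I_v$ and $I_w$ are contained in $(0,1)$, some element of $F'$ maps $I_v$ linearly onto $I_w$.

Let $M$ be $[0,1]$ or $S^1$. For real $r\ge1$, we write $\diff^r_+(M)$ for the group of orientation-preserving diffeomorphisms of class $C^{\lfloor r\rfloor}$ whose last derivative is H\"older continuous of exponent $r-\lfloor r\rfloor$. There is no H\"older condition when $r$ is an integer. The \emph{critical regularity} of a group on $M$ is the supremum of the numbers $r$ for which it embeds in $\diff^r_+(M)$.

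An \emph{orbital} of a homeomorphism of an interval, or of a group of them, is a connected component of the set of points that it moves. The rigidity theorem that we need is the following.

\begin{thm}[Brum, Matte Bon, Rivas and Triestino \cite{bmrt}]\label{rigidity}
Every faithful action of $F$ by orientation-preserving $C^1$ diffeomorphisms of a compact interval, with no global fixed point in the interior $O$, is semiconjugate to the standard action. That is, there is a continuous monotone surjection $\pi:O\to(0,1)$ which is $F$-equivariant.
\end{thm}

We also need two standard results on invariant measures; both can be found in \cite{navasbook}.
\begin{enumerate}
\item (Plante \cite{plante}) A finitely generated abelian group of orientation-preserving homeomorphisms of an open interval, with no global fixed point, preserves a nonzero Radon measure $\nu$. The signed measure $\nu[x,h(x))$ is independent of $x$, and defines a nonzero homomorphism to $\rr$, the \emph{translation number}.
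\item (Margulis \cite{margulis}) A group of orientation-preserving homeomorphisms of $S^1$ with no nonabelian free subgroup preserves a probability measure. Its commutator subgroup then fixes the support of the measure pointwise.
\end{enumerate}

\section{Binary trees}

Let $\theta=(\sqrt5-1)/2$, and put $p_0=\theta$ and $p_1=\theta^2$, so that $p_0+p_1=1$.

\begin{defn}
A real number $\alpha>1$ is \emph{admissible} if $\mu=\theta^{\alpha-1}$ is an algebraic integer, all of whose Galois conjugates have modulus at least $\mu$.
\end{defn}

Every rational $\alpha>1$ is admissible. Indeed, if $\alpha-1=k/l$, then $\mu^l=\theta^k$, so $\mu$ is an algebraic integer, and each of its conjugates has $l$-th power $\theta^k$ or $(-1/\theta)^k$. There are also irrational admissible numbers, such as the one for which $\mu=\sqrt2-1$.

We fix an admissible $\alpha$ from now on. The ring $\Lambda=\zz[\mu]\subset\rr$ is a free abelian group of finite rank. Put $\mu_0=\mu$ and $\mu_1=\mu^2$. For a binary word $w=i_1\cdots i_n$, let $p_w=p_{i_1}\cdots p_{i_n}$ and $\mu_w=\mu_{i_1}\cdots\mu_{i_n}$. Then
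\begin{equation}\label{weights}
\mu_w=p_w^{\,\alpha-1}\qquad\text{and}\qquad\sum_{|w|=n}p_w=1\quad\text{for every }n.
\end{equation}

We think of a function $D\to\Lambda$ as a labelling of the infinite binary tree, with the value at $d_w$ written on the node $w$. For $\lambda\in\Lambda$ and $d\in D$, let $\delta_d(\lambda)$ be the function with value $\lambda$ at $d$ and $0$ elsewhere. Let $u_w(\lambda)$ be the function which vanishes outside the interior of $I_w$ and satisfies
$$
u_w(\lambda)(d_{wv})=\mu_v\lambda\qquad\text{for every word }v.
$$
These are our periodic patterns. Adding a caret at $w$ gives the relation
\begin{equation}\label{caret}
u_w(\lambda)=u_{w0}(\mu_0\lambda)+\delta_{d_w}(\lambda)+u_{w1}(\mu_1\lambda).
\end{equation}

Let $T$ be a finite binary tree with $n$ leaves. We denote by $A_T$ the additive group of functions which agree with some $u_w(\lambda_w)$ in the interior of $I_w$, for each leaf $w$, and which take arbitrary values in $\Lambda$ at the $n-1$ points separating the leaves. These finitely many values play the role of the debris in \cite{bc}. Reading from left to right, we have $A_T\cong\Lambda^{2n-1}$. By \eqref{caret}, $A_T\subset A_{T'}$ whenever $T\subset T'$. We call the elements of $A=\bigcup_T A_T$ \emph{eventually periodic}.

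The group $F$ acts on functions by $(f\cdot a)(d)=a(f\ii d)$. If $f$ maps $I_w$ linearly onto $I_{w'}$, then $f\cdot u_w(\lambda)=u_{w'}(\lambda)$. So an element with tree pair $(T,T')$ maps $A_T$ onto $A_{T'}$, and since the first tree can be taken as large as we like, $A$ is invariant.

\begin{defn}
The group $G_\alpha$ is the semidirect product $A\rtimes F$.
\end{defn}

\section{Finiteness properties}

\begin{prop}\label{finite}
The group $G_\alpha$ is of type $F_\infty$. In particular, it is finitely presented.
\end{prop}

\begin{proof}
We add labels to the cube complex of Stein \cite{stein} and Farley \cite{farley}. A \emph{marking} with $n$ pieces is an increasing piecewise-linear homeomorphism $v:[0,n]\to[0,1]$ with dyadic breakpoints and slopes powers of $2$. To \emph{expand} its $j$-th piece is to precompose it with the map $[0,n+1]\to[0,n]$ which has slope $1/2$ on $[j-1,j+1]$ and slope $1$ elsewhere. Any two markings have a common iterated expansion, and the iterated expansions of $v$ correspond to the finite binary forests with $n$ roots. The group $F$ acts freely and transitively on the markings with $n$ pieces. A tree $T$ gives a marking $v_T$, linear on each piece, and for $v=fv_T$ we set $A_v=f\cdot A_T$. This does not depend on the choice of $f$ and $T$. The groups $A_v$ increase under expansion, and those attached to the iterated expansions of any one marking exhaust $A$.

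Let $Y$ be the cube complex whose vertices are the pairs $(v,C)$, where $C$ is a coset of $A_v$ in $A$. An expansion $v'$ of $v$ gives an edge from $(v,C)$ to $(v',C+A_{v'})$, and expansions of $k$ distinct pieces span a $k$-cube. The group $G_\alpha$ acts by $(a,f)(v,C)=(fv,a+f\cdot C)$. The stabilizer of a cube whose lowest vertex is $(v,C)$ is $A_v$, which is free abelian of finite rank. The action is transitive on the vertices with $n$ pieces, so it is cocompact on the subcomplex spanned by the vertices with at most $n$ pieces.

We check that $Y$ is contractible. For a vertex $y$, let $Y_y$ be the subcomplex spanned by its iterated expansions. This is the usual cube complex of finite forests, which is contractible. An intersection $Z$ of finitely many $Y_y$ is nonempty, because any two vertices have a common iterated expansion. It lies in a single complex of forests, and it is the union of the $Y_z$ with $z$ a vertex of $Z$. Finite intersections of these $Y_z$ are of the same form, as we see by taking unions of forests. By the nerve lemma $Z$ is contractible, and by the nerve lemma again, so is $Y$.

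Now consider the descending link $L_n$ of a vertex $(v,C)$ with $n$ pieces. For $1\le j<n$, let $v_j$ be the marking obtained by merging the pieces $j$ and $j+1$. The vertices of $L_n$ are the pairs $(j,C_j)$, where $C_j$ is a coset of $A_{v_j}$ contained in $C$; we call $j$ the position of the vertex. By \eqref{caret}, the subgroup $A_{v_j}$ of $A_v\cong\Lambda^{2n-1}$ is obtained by requiring three consecutive coordinates to have the form $(\mu_0\lambda,\lambda,\mu_1\lambda)$. These triples of coordinates are disjoint for positions differing by at least $2$, so the corresponding cosets can be chosen independently. Hence $L_n$ is a flag complex, in which two vertices are adjacent exactly when their positions differ by at least $2$.

For $n\ge4$, the star of a vertex in position $n-1$ contains all the simplices with positions at most $n-3$. The vertices outside this star are pairwise nonadjacent, and their links are copies of $L_{n-2}$ and $L_{n-3}$ inside the star. So $L_n$ is homotopy equivalent to a wedge of suspensions of these two complexes. By induction, the connectivity of $L_n$ tends to infinity with $n$. The Morse lemma of Bestvina and Brady \cite{bb} and Brown's criterion \cite[Corollary 3.3]{brown} now show that $G_\alpha$ is of type $F_\infty$.
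\end{proof}

\section{A useful subgroup}

The following observation lets us reduce questions about the circle, and about subgroups of finite index, to actions of $G_\alpha$ on the interval.

\begin{prop}\label{copy}
The normal closure $N$ of $F'$ in $G_\alpha$ contains a copy of $G_\alpha$.
\end{prop}

\begin{proof}
For $a\in A$ and $f\in F$, let $a_w$ and $f_w$ be their copies rescaled to $I_w$, extended by zero and by the identity respectively. The map
$$
(a,f)\longmapsto(a_{01}-a_{10},\,f_{01}f_{10})
$$
is an injective endomorphism of $G_\alpha$. The element $f_{01}f_{10}$ lies in $F'$. If $h\in F'$ maps $I_{01}$ linearly onto $I_{10}$, then $a_{01}-a_{10}=a_{01}-h\cdot a_{01}$ is a commutator with $h$, so it lies in $N$.
\end{proof}

Since $F'$ is infinite and simple, $N$ is contained in every subgroup of finite index of $G_\alpha$. It is also contained in the commutator subgroup. The group $G_\alpha$ has no nonabelian free subgroups, since neither $A$ nor $F$ does. So by the theorem of Margulis, $N$ has a global fixed point in every orientation-preserving action of $G_\alpha$ on the circle. Cutting the circle at that point, we obtain the following.

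\begin{cor}\label{reduction}
If a subgroup of finite index of $G_\alpha$ embeds in $\diff^r_+([0,1])$ or in $\diff^r_+(S^1)$, then $G_\alpha$ embeds in $\diff^r_+([0,1])$.
\end{cor}

\section{Critical regularity of $G_\alpha$}\label{regularity}

We can now state the main result.

\begin{thm}\label{main}
Let $\alpha>1$ be admissible, for instance rational, and let $M$ be $[0,1]$ or $S^1$. The group $G_\alpha$ is of type $F_\infty$, and it embeds in $\diff^\beta_+(M)$ for every $1\le\beta<\alpha$. No subgroup of finite index of $G_\alpha$ embeds in $\diff^\alpha_+(M)$.
\end{thm}

Choosing a rational number between two given regularities, we deduce the following.

\begin{cor}
For all $1\le r<s\le\infty$ there is a finitely presented group which embeds in $\diff^r_+(M)$ but not in $\diff^s_+(M)$.
\end{cor}

Since there are only countably many finitely presented groups, not every real number can be realized as in \cite{kk}. Our examples also differ from those of \cite{kk} in two other ways: their commutator subgroups are not simple, and the supremum defining their critical regularity is not attained.

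The proof of Theorem \ref{main} takes up the remainder of the paper. We have already established type $F_\infty$, and in this section we construct the actions. Given $1\le\beta<\alpha$, choose $\gamma\in(\beta,\alpha)$ which is not an integer, and put
$$
\ell_i=\mu_i^{1/(\gamma-1)}=p_i^{(\alpha-1)/(\gamma-1)}<p_i.
$$
Then $\ell_0+\ell_1<1$. Consider the affine maps $S_0(x)=\ell_0x$ and $S_1(x)=1-\ell_1(1-x)$. For $w=i_1\cdots i_n$, let $S_w=S_{i_1}\cdots S_{i_n}$, which has slope $\ell_w=\mu_w^{1/(\gamma-1)}$. Let $E=[\ell_0,1-\ell_1]$. The intervals $E_w=S_w(E)$ are the closures of the gaps of a Cantor set, and they are ordered in the same way as the points $d_w$.

Choose two $C^\infty$ diffeomorphisms $L$ and $R$ of $E$, and a nonzero $C^\infty$ vector field supported in the interior of $E$, with flow $\varphi^t$. We require the three supports to be disjoint, $L$ to be affine of slope $\ell_1$ near the left endpoint, and $R$ to be affine of slope $\ell_0$ near the right endpoint.

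We first let $F$ act, with an invariant Cantor set as in the work of Ghys and Sergiescu \cite{gs}. Suppose that $f(d_w)=d_{w'}$. There are integers $i$ and $j$ such that, for all large $n$, the element $f$ maps $I_{w01^n}$ linearly onto $I_{w'01^{n+i}}$ and $I_{w10^n}$ linearly onto $I_{w'10^{n+j}}$. We let $f$ act on $E_w$ as
$$
S_{w'}L^iR^jS_w\ii,
$$
and extend by continuity. The exponents add under composition, so this is an action. If $f$ maps $I_v$ linearly onto $I_{v'}$, it acts on $S_v[0,1]$ as the affine map $S_{v'}S_v\ii$. In particular, just to the left of $E_w$ it acts as $S_{w'}(S_0S_1^iS_0\ii)S_w\ii$. The map in parentheses is affine of slope $\ell_1^i$ and fixes the left endpoint of $E$, so it matches $L^i$. The same holds on the right. Thus $f$ is affine outside finitely many of the $E_w$, and it is a $C^\infty$ diffeomorphism.

Next, we let $a\in A$ act on each $E_w$ as $S_w\varphi^{a(d_w)}S_w\ii$, and as the identity elsewhere. The flow commutes with $L$ and $R$, so we obtain an action of $A\rtimes F$. It is faithful, because the action on the set of gaps determines the element of $F$, and $t\mapsto\varphi^t$ is injective.

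It remains to check the regularity of $a$. Since $a$ is eventually periodic, we have $|a(d_w)|=O(\mu_w)$. Let $a^w$ be the function equal to $a-{\rm id}$ on $E_w$ and to zero elsewhere. It is smooth, and for each fixed $j$ its $j$-th derivative is
$$
O(\mu_w\ell_w^{1-j})=O(\ell_w^{\gamma-j}).
$$
Put $k=\lfloor\gamma\rfloor$. The $a^w$ have disjoint supports, so their sum converges in the $C^k$ norm. The estimates for $j=k$ and $j=k+1$ show that the $k$-th derivatives of the $a^w$ are H\"older of exponent $\gamma-k$, with a constant independent of $w$. As the supports are disjoint, the same holds for their sum. The derivative of $a$ is everywhere positive, so $a$ is a $C^\gamma$ diffeomorphism.

Finally, near $0$ each $f\in F$ acts as a power of $S_0$. We extend it to $[-1,0]$ by the same power of a fixed $C^\infty$ diffeomorphism, which is linear of slope $\ell_0$ near $0$ and the identity near $-1$. We do the same at $1$, and extend the elements of $A$ by the identity. This gives a faithful $C^\gamma$ action supported in a compact subset of $(-1,2)$, and hence an embedding of $G_\alpha$ in $\diff^\beta_+(M)$ for both choices of $M$.

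To see that class $C^\alpha$ cannot be reached, we have to find these boxes in an arbitrary action and bound their lengths from below. This is done in the next section.

\section{Metric properties of actions of $G_\alpha$}

In this section all diffeomorphisms belong to $\diff^\alpha_+([0,1])$. We fix $\varepsilon\in(0,1)$ with $1+\varepsilon\le\alpha$. The \emph{displacement} of $h$ on an interval $J$ is $\sup_{x\in J}|h(x)-x|$. By the theorems of Rolle and Taylor, each $h$ has a constant $C_h$ with the following two properties.
\begin{enumerate}
\item[(a)] If $h$ fixes both endpoints of $J$, its displacement on $J$ is at most $C_h|J|^{1+\varepsilon}$.
\item[(b)] If an endpoint of $J$ is an accumulation point of fixed points of $h$, its displacement on $J$ is at most $C_h|J|^\alpha$.
\end{enumerate}
The \emph{distortion} of $g$ on $J$ is $\sup_{x,y\in J}g'(x)/g'(y)$. If it is at most $C$, and $h$ preserves $J$ and has displacement $\eta$ on it, then $ghg\ii$ has displacement at least $\eta|gJ|/(C|J|)$ on $gJ$.

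Our control of distortion follows the method of \cite{dkn}. Given diffeomorphisms $g_0,g_1$ and a word $w=i_1\cdots i_n$, we write $g_w=g_{i_1}\cdots g_{i_n}$.

\begin{prop}\label{random}
Suppose that the intervals $g_wJ$ have pairwise disjoint interiors. Then there is a constant $C$, and for each $n$ a set $W_n$ of words of length $n$, such that $\sum_{w\in W_n}p_w\ge1/2$ and $g_w$ has distortion at most $C$ on $J$ for every $w\in W_n$.
\end{prop}

\begin{proof}
Let $H$ be an $\varepsilon$-H\"older constant for both $\log g_0'$ and $\log g_1'$. By the chain rule, the logarithm of the distortion of $g_w$ on $J$ is at most $H\sum_v|g_vJ|^\varepsilon$, where $v$ runs over the proper suffixes of $w$. Give each word $w$ of length $n$ the probability $p_w$. By H\"older's inequality, the expected contribution of the suffix of length $m$ is
$$
\sum_{|v|=m}p_v|g_vJ|^\varepsilon\le\Big(\sum_{|v|=m}p_v^{1/(1-\varepsilon)}\Big)^{1-\varepsilon}\Big(\sum_{|v|=m}|g_vJ|\Big)^\varepsilon\le q^m,
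$$
where $q=\big(p_0^{1/(1-\varepsilon)}+p_1^{1/(1-\varepsilon)}\big)^{1-\varepsilon}<1$. So the expected logarithm of the distortion is at most $H/(1-q)$ for every $n$, and Markov's inequality gives the result.
\end{proof}

From now on, $c$ denotes the word $01$, and $g_0,g_1$ are elements of $F$ such that $g_i$ maps $I_c$ linearly onto $I_{ci}$. Then $g_w$ maps $I_c$ linearly onto $I_{cw}$.

Given an action of $F$ by diffeomorphisms, we call an orbital $O$ of $F$ \emph{essential} if $F'$ acts nontrivially on it. The action on $O$ is then faithful, so Theorem \ref{rigidity} provides a semiconjugacy $\pi:O\to(0,1)$. Its \emph{fibers} $\pi\ii(x)$ are points or compact intervals.

\begin{prop}\label{centralizer}
A diffeomorphism $h$ which commutes with an action of $F$ is the identity on every essential orbital $O$.
\end{prop}

\begin{proof}
Let $B=\pi\ii(I_c)$. The elements $g_0^2$ and $g_1^2$ map $B$ onto disjoint subintervals of $B$, and they do the same to each $h^nB$. Suppose that $hO\ne O$. Then the orbitals $h^nO$ are disjoint and converge to a point $y$. Their endpoints are fixed by $F$, so $g_0^2$ and $g_1^2$ have derivative $1$ at $y$. But for each $n$, one of them has derivative at most $1/2$ somewhere in $h^nB$, a contradiction. So $hO=O$.

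Two points of $O$ lie in different fibers exactly when every compact subset of $O$ is contained in some $F$-translate of the interval between them. Hence $h$ permutes the fibers. The induced homeomorphism of $(0,1)$ commutes with $F$, so it preserves the support of every element of $F$, and is therefore the identity.

If $h$ is nontrivial on $O$, it then has an orbital $J$ contained in a fiber. All $F$-translates of $J$ are orbitals of $h$, so we may assume that $\pi(J)$ lies strictly between $I_{c00}$ and $I_{c11}$. The images of $J$ under the positive words in $g_0^2$ and $g_1^2$ are then disjoint. By Proposition \ref{random}, infinitely many of these words $g$ have uniformly bounded distortion on $J$. For these, the displacement of $h=ghg\ii$ on $gJ$ is bounded below by a fixed multiple of $|gJ|$. Since $|gJ|$ can be arbitrarily small, this contradicts (a).
\end{proof}

Suppose now, for a contradiction, that $G_\alpha$ is a subgroup of $\diff^\alpha_+([0,1])$. We keep the additive notation for elements of $A$.

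\begin{prop}\label{fibers}
Let $O$ be an essential orbital of $F$, and let $a\in A$ and $x\in(0,1)$.
\begin{enumerate}
\item If the function $a$ vanishes near $x$, then $a$ acts as the identity on $\pi\ii(x)$.
\item In any case, $a$ preserves $\pi\ii(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $a$ vanishes on an interval $(y,z)$ with dyadic endpoints. Then $a$ commutes with $F_{[y,z]}\cong F$. The interval $\pi\ii((y,z))$ lies in an essential orbital of $F_{[y,z]}$, so $a$ is the identity on it by Proposition \ref{centralizer}. This proves (1).

For (2), let $[y,z]\subset(0,1)$ be any closed neighborhood of $x$. Using a sufficiently large tree, write $a=a'+a''$ in $A$, where $a'$ vanishes near $x$ and $a''$ vanishes outside $[y,z]$. By (1), $a'$ is the identity on $\pi\ii(x)$, and $a''$ is the identity on $O\setminus\pi\ii([y,z])$. So $a$ maps $\pi\ii(x)$ into $\pi\ii([y,z])$. As $[y,z]$ is arbitrary and the same holds for $-a$, the fiber is preserved.
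\end{proof}

In particular, two elements of $A$ which agree as functions near $x$ act in the same way on $\pi\ii(x)$. Also, the endpoints of all fibers are fixed by $A$, so each endpoint is an accumulation point of fixed points of $A$.

\begin{prop}\label{box}
There is an essential orbital for which the subgroup $u_c(\Lambda)$ acts nontrivially on the fiber $K=\pi\ii(d_c)$.
\end{prop}

\begin{proof}
Each essential orbital is invariant under $G_\alpha$, by Proposition \ref{fibers}, and $F'$ acts trivially outside their union. For distinct $d,d'\in D$, the element $\delta_d(1)-\delta_{d'}(1)$ is a commutator with an element of $F'$, so it also acts trivially there. Since the action is faithful, $\delta_d(1)$ or $\delta_{d'}(1)$ acts nontrivially on some essential orbital. Conjugating by $F$, so does $\delta_{d_c}(1)$. By Proposition \ref{fibers}, it is nontrivial on the fiber $K$ over $d_c$.

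Suppose that $u_c(\Lambda)$ acts trivially on $K$. Choose $t\in F$ supported in $I_{c0}$ and mapping $I_{c01}$ linearly onto $I_{c011}$. It preserves $K$, so $t\cdot u_c(\lambda)-u_c(\lambda)$ acts trivially on $K$ for every $\lambda$. Near $d_c$, this function agrees with
$$
u_{c011}\big((1-\mu_1)\mu_0\mu_1\lambda\big).
$$
The nonzero ideal $(1-\mu_1)\mu_0\mu_1\Lambda$ has finite index in $\Lambda$, and the group of increasing homeomorphisms of $K$ is torsion-free. Hence all of $u_{c011}(\Lambda)$ acts trivially on $K$. So does $u_{c0}(\Lambda)$, whose elements agree with elements of $u_{c011}(\Lambda)$ near $d_c$. By the symmetric argument, so does $u_{c1}(\Lambda)$. Now \eqref{caret} shows that $\delta_{d_c}(1)$ is trivial on $K$, a contradiction.
\end{proof}

We fix this orbital, and put $K_w=g_wK=\pi\ii(d_{cw})$. These disjoint intervals are our boxes. Near $d_{cw}$, the function $u_c(\lambda)$ agrees with $u_{cw}(\mu_w\lambda)=g_w\cdot u_c(\mu_w\lambda)$. Therefore
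\begin{equation}\label{conjugate}
u_c(\lambda)=g_w\,u_c(\mu_w\lambda)\,g_w\ii\qquad\text{on }K_w.
\end{equation}
We compare the two sides of this equation in three steps. The letters $\kappa_1,\kappa_2,\dots$ denote positive constants independent of $w$ and $\lambda$.

\begin{enumerate}
\item {\bf Displacement and translation number.} Let $J\subset K$ be an orbital of the finitely generated abelian group $u_c(\Lambda)$. Let $\nu$ be an invariant Radon measure on $J$, and let $\rho:\Lambda\to\rr$ be the corresponding nonzero translation number. Fix $y<z$ in $J$. If $\rho(\lambda)\ne0$, put
$$
m=\big\lfloor\nu[y,z]/|\rho(\lambda)|\big\rfloor+1.
$$
The $m$-th power of $u_c(\lambda)$ or of its inverse moves $y$ beyond $z$, so one of the $m$ steps has length at least $(z-y)/m$. Thus the displacement of $u_c(\lambda)$ on $K$ is at least $\kappa_1\min\{1,|\rho(\lambda)|\}$.

\item {\bf Decay of translation numbers.} Let $\lambda_1,\dots,\lambda_e$ be a basis of $\Lambda$. The $e$ embeddings $\sigma$ of $\qq(\mu)$ in $\mathbb C$ are linearly independent, so the matrix $(\sigma(\lambda_j))$ is invertible and we can write $\rho=\sum_\sigma b_\sigma\sigma$, with coefficients not all zero. Then $\rho(\mu_w\lambda_j)=\sum_\sigma b_\sigma\sigma(\mu_w)\sigma(\lambda_j)$, and the invertibility of the matrix gives
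$$
\max_j|\rho(\mu_w\lambda_j)|\ge\kappa_2\max_\sigma|b_\sigma\sigma(\mu_w)|\ge\kappa_3\mu_w.
$$
The last inequality holds because $\alpha$ is admissible and $\mu_w$ is a power of $\mu$. By the first step, for every $w$ there is a $j$ such that $u_c(\mu_w\lambda_j)$ has displacement at least $\kappa_4\mu_w$ on $K$.

\item {\bf Lengths of the boxes.} Apply Proposition \ref{random} to $g_0$, $g_1$ and $K$, and let $w\in W_n$. By \eqref{conjugate} and the bound on distortion, one of the finitely many diffeomorphisms $u_c(\lambda_j)$ has displacement at least $\kappa_5\mu_w|K_w|$ on $K_w$. The endpoints of $K_w$ are accumulation points of its fixed points, so by (b) this displacement is at most $\kappa_6|K_w|^\alpha$. Using \eqref{weights}, we obtain
$$
|K_w|\ge\kappa_7\,\mu_w^{1/(\alpha-1)}=\kappa_7\,p_w.
$$
\end{enumerate}

Adding these inequalities over $w\in W_n$, we find that for every $n$ the boxes $K_w$ with $|w|=n$ have total length at least $\kappa_7/2$. This is impossible, since all the boxes are disjoint subintervals of $[0,1]$. Hence $G_\alpha$ does not embed in $\diff^\alpha_+([0,1])$. By Corollary \ref{reduction}, none of its subgroups of finite index embeds in $\diff^\alpha_+(M)$. Together with Proposition \ref{finite} and the actions of Section \ref{regularity}, this completes the proof of Theorem \ref{main}.

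\end{document}
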